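\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fN}{\mathfrak N}
\newcommand{\bD}{\mathbf D}
\newcommand{\kk}{{\underline k}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\cl}{\mathrm{cl}}
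\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\dif}{\mathrm{dif}}
\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{Ramification and singularities of Hilbert eigenvarieties at classical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every totally real field and every prime $p$, we determine the classical points of cohomological weight at which the cuspidal Hilbert eigenvariety ramifies over the weight space. There is no hypothesis on slopes, Hecke polynomials or Galois representations. Outside one class of CM forms, which is empty when $p$ is unramified, we also describe the completed local ring at these points. It is a Cohen--Macaulay determinantal ring, and it fails to be Gorenstein exactly when crystalline Frobenius is scalar at some prime above $p$. This gives the exact dimension of the tangent space of the weight fiber whenever crystalline Frobenius is semisimple, and an exponential lower bound for the ramification degree. The main tool is an $R=T$ criterion for determinantal rings that requires no patching.
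\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a totally real field $F$ of degree $d$, a prime $p$, and an ideal $\fN$ of $\cO_F$ prime to $p$. Let
\[
 \wt\colon \cE\longrightarrow \cW
\]
be the cuspidal Hilbert eigenvariety of tame level $K_1(\fN)$ of Andreatta--Iovita--Pilloni (\cite{AIPa,AIPb}), with its map to the weight space. Both spaces have dimension $d+1$. We study $\wt$ near the point $x$ attached to a classical cuspidal eigenform $f$ of cohomological weight $(\kk,w)$, with Iwahori level at $p$ and new of level $\fN$ away from $p$.

Let $\rho$ be the Galois representation of $f$, and let $\alpha_\fp$ be the $U_\fp$-eigenvalue of $f$ for $\fp\mid p$. Hsu (\cite[Theorems 1.1 and 1.2]{Hsu}) treated the case in which $p$ splits completely in $F$ and $\val_p(\alpha_\fp)\ne\frac{w-1}2$ for all $\fp$. She showed that $x$ is then ramified if and only if, for some $\fp$, the representation $\rho|_{\Gal_{F_\fp}}$ is split and $\alpha_\fp$ has critical slope. She also showed that the number of such primes is a lower bound for the dimension of the tangent space $T_x\cE_{\wt(x)}$ of the fiber.

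We remove both hypotheses. The answer involves the following notions, made precise in Definition~\ref{defn:crit}. A $p$-adic embedding $\tau$ of $F$, inducing $\fp$, is \emph{critical} if the Hodge line of $\rho$ at $\tau$ is an eigenline of crystalline Frobenius with eigenvalue $\alpha_\fp$. A prime $\fp$ is \emph{irregular} if $f$ is old at $\fp$ and $\alpha_\fp$ is a double root of the Hecke polynomial. An irregular prime is \emph{scalar} if crystalline Frobenius at $\fp$ is a scalar. Put
\[
 c=\#\{\text{critical embeddings}\},\qquad r=\#\{\text{irregular primes}\},\qquad r'=\#\{\text{irregular non-scalar primes}\}.
\]
Crystalline Frobenius is conjectured to be semisimple, which would mean that $r'=0$. Scalar primes do occur, and every embedding inducing a scalar prime is critical. Our first theorem also involves the theta operator $\Theta$ of Section~\ref{subsec:theta}.

\begin{thm}\label{thm:A}
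Let $F$ and $p$ be arbitrary. The following are equivalent.
\begin{enumerate}
 \item The weight map is ramified at $x$.
 \item The generalized eigenspace of $f$ in the overconvergent cusp forms of weight $(\kk,w)$ has dimension at least $2$.
 \item $c+r>0$.
\end{enumerate}
The following are also equivalent.
\begin{enumerate}
 \item[(a)] This generalized eigenspace contains a non-classical form.
 \item[(b)] $f$ lies in the image of $\Theta$.
 \item[(c)] $c>0$.
\end{enumerate}
\end{thm}

Our second theorem measures the ramification. Call $f$ \emph{exceptional} if it has CM by a quadratic extension of $F$ contained in $F(\mu_{p^\infty})$. This can only happen if every prime above $p$ has even ramification index (Lemma~\ref{lem:exc}). Let $T$ and $\Lambda$ be the completed local rings of $\cE$ at $x$ and of $\cW$ at $\wt(x)$, and put $n_\fp=[F_\fp:\QQ_p]$.

\begin{thm}\label{thm:B}
Assume that $f$ is not exceptional.
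\begin{enumerate}
 \item $T$ is the determinantal Galois deformation ring $R$ of Definition~\ref{defn:R}. It is Cohen--Macaulay, and free over $\Lambda$.
 \item We have $c+r-r'\le \dim T_x\cE_{\wt(x)}\le c+r$. In particular, if crystalline Frobenius is semisimple at all $\fp\mid p$, then
 \[
  \dim T_x\cE_{\wt(x)}=c+r.
 \]
 \item Let $c'$ be the number of critical embeddings that do not induce a scalar prime. The ramification degree satisfies
 \[
  \operatorname{rank}_\Lambda T\ \ge\ 2^{c'}\prod_{\fp\ \mathrm{scalar}}(n_\fp+2).
 \]
 \item The Cohen--Macaulay type of $T$ is $\prod_{\fp\ \mathrm{scalar}}(n_\fp+1)$. Thus $\cE$ is Gorenstein at $x$ if and only if no prime is scalar. If $r'=0$, then
 \[
  \dim T_x\cE=d+1+\sum_{\fp\ \mathrm{scalar}}(n_\fp+1),
 \]
 and $\cE$ is smooth at $x$ if and only if $r=0$.
\end{enumerate}
\end{thm}

Under the hypotheses of \cite{Hsu}, the form $f$ is not exceptional, $r=0$, and $c$ counts the primes at which $\rho$ is split and the slope is critical (Lemma~\ref{lem:Qp}). So Hsu's lower bound is an equality, and the ramification degree is at least $2^c$.

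Singular points are easy to find. Let $f$ come by base change from a non-CM elliptic curve over $\QQ$ with good reduction at $p$ and $a_p=0$, and let $F$ be real quadratic with $p$ inert. For instance, take $X_0(11)$, $p=19$ and $F=\QQ(\sqrt2)$. Crystalline Frobenius at $p\cO_F$ is the scalar $-p$. By Theorem~\ref{thm:B}, the threefold $\cE$ is not Gorenstein at $x$, and its tangent space there has dimension $6$. The fiber has tangent dimension $3>d$, and the ramification degree is at least $4$.

We now compare with other work. For $F=\QQ$, the relation between theta operators, local splitting and ramification is due to Coleman \cite{Col}, Breuil--Emerton \cite{BE} and Bergdall \cite{Ber14}. That critical embeddings force weights to be constant to first order is an idea of Bergdall (\cite{Ber14,Ber17}). For general $F$ and $p$, Bergdall--Hansen \cite{BH} proved smoothness of the middle-degree Hilbert eigenvariety at ``decent'' points with $r=0$. Balasubramanyam--Bergdall--Longo (\cite[Theorem 1]{BBL}) proved that a ``very decent'' point of that eigenvariety is ramified if and only if it is critical in the sense of overconvergent cohomology. Their condition requires $r=0$, and at critical points it includes hypotheses on the adjoint Selmer group and on companion points.

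When $r=0$, the ring $R$ is regular, and our tangent space computation is close to that of \cite{BH}. The main new content of Theorem~\ref{thm:B} is the case $r>0$, which is also excluded from the local models of Breuil--Hellmann--Schraen \cite{BHS}. For $F=\QQ$ no prime is scalar, and Betina--Williams \cite{BW} showed that the eigencurve is Gorenstein at irregular points, should any exist. Singularities of a different, endoscopic, origin were described by Johansson--Ludwig \cite{JL} on eigenvarieties for $\mathrm{SL}_2$.

The proof of Theorem~\ref{thm:B} goes as follows. The existence of a crystalline period at $\fp$ says that a certain matrix over a Galois deformation ring does not have maximal rank. This gives a surjection $R\to T$. If $R$ is singular it need not be a domain, so comparing dimensions no longer shows that the map is injective. We use instead the fact that $U_\fp$ acts non-semisimply on classical forms when $\fp$ is irregular. Proposition~\ref{prop:crit} propagates this along an Eagon--Northcott complex, and shows that $R$ acts faithfully on overconvergent forms. It is a determinantal relative of Wiebe's criterion for complete intersections (\cite{Wie}); see \cite{BIK} for another criterion that avoids patching.

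Some questions are left open. Exceptional forms are excluded from Theorem~\ref{thm:B} only so that we can quote the vanishing of $H^1_f(F,\ad\rho)$ from Newton--Thorne \cite{NT}, and the theorem holds whenever this group vanishes. In the conjecturally empty case $r'>0$, we determine the tangent dimension of the fiber only up to $r'$. We do not address the conjecture in \cite{Hsu} that local splitting forces complex multiplication.

\subsection*{Structure of the paper}
Sections~\ref{sec:HMF}--\ref{sec:eigen} collect what we need about modular forms, Galois representations and the eigenvariety. Section~\ref{sec:class} relates non-classical generalized eigenforms to theta operators. In Section~\ref{sec:def} we construct $R$ and prove Theorem~\ref{thm:A}. Section~\ref{sec:local} contains the $R=T$ criterion and the proof of Theorem~\ref{thm:B}.

\subsection*{Notations}
We work over a finite extension $L$ of $\QQ_p$ that splits $F$ and over which $f$ and $\rho$ are defined. Let $\Sigma=\Hom(F,L)=\coprod_{\fp\mid p}\Sigma_\fp$, so that $\#\Sigma_\fp=n_\fp$. Let $s$ be the number of primes above $p$, and fix uniformizers $\varpi_\fp$. The cyclotomic character $\chi$ has Hodge--Tate weight $-1$. A tangent vector $\xi$ of a local $L$-algebra is viewed both as a homomorphism to $L[\varepsilon]/\varepsilon^2$ and as a derivation to $L$.

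\section{Hilbert modular forms}\label{sec:HMF}

\subsection{Weights and Hecke operators}
An \emph{integral weight} is a pair $(\kk,w)\in\ZZ^\Sigma\times\ZZ$ with all $k_\tau\equiv w\bmod 2$. It is \emph{cohomological} if all $k_\tau\ge2$. Put $\nu_\tau=(w-k_\tau)/2$. We use the normalizations of \cite{TX,Hsu}. The space $S^\dagger_{(\kk,w)}$ of overconvergent cusp forms of tame level $K_1(\fN)$ contains the space $S_{(\kk,w)}$ of classical cusp forms with Iwahori level at $p$.

Let $\cH$ be the commutative algebra generated by $T_\fl,S_\fl$ for $\fl\nmid\fN p$ and $U_\fp$ for $\fp\mid p$. Let $\cH^+$ be obtained by adjoining $U_\fl$ for $\fl\mid\fN$. By the $q$-expansion principle, an $\cH^+$-eigenform in $S^\dagger_{(\kk,w)}$ is determined up to a scalar by its eigenvalues.

From now on $(\kk,w)$ is the weight of $f$, and $\pi$ is its automorphic representation. Let
\[
 V^\cl\subset V^+\subset V^\dagger
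\]
be the generalized eigenspaces of $f$ for $\cH$ on $S_{(\kk,w)}$, for $\cH^+$ on $S^\dagger_{(\kk,w)}$, and for $\cH$ on $S^\dagger_{(\kk,w)}$, respectively. The first inclusion holds because $f$ is new away from $p$. The space in Theorem~\ref{thm:A} is $V^\dagger$.

Put $\mu_\fp=2$ if $\fp$ is irregular and $\mu_\fp=1$ otherwise. If $\pi_\fp$ is unramified, then $U_\fp$ acts on its Iwahori invariants by the companion matrix of the Hecke polynomial. Otherwise $\pi_\fp$ is an unramified twist of the Steinberg representation, and these invariants form a line. By multiplicity one, $V^\cl$ is therefore free of rank one over
\begin{equation}\label{eq:C}
 C=L[a_\fp:\fp\mid p]/(a_\fp^{\mu_\fp}:\fp\mid p),
\end{equation}
where $a_\fp$ acts as $\alpha_\fp^{-1}U_\fp-1$. The operators $T_\fl$ and $S_\fl$ act on $V^\cl$ by scalars.

\subsection{Theta operators}\label{subsec:theta}
For $J\subset\Sigma$, let $\kk^J$ be obtained from $\kk$ by replacing $k_\tau$ with $2-k_\tau$ for $\tau\in J$. For $\tau\in J$ there is a continuous $\cH^+$-equivariant map
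\[
 \Theta_\tau\colon S^\dagger_{(\kk^J,w)}\longrightarrow S^\dagger_{(\kk^{J\setminus\{\tau\}},w)}.
\]
Up to a non-zero constant, it multiplies the coefficient of $q^\beta$ by $\tau(\beta)^{k_\tau-1}$, so it is injective. It is the restriction, to strict neighborhoods of the ordinary locus, of a differential operator in the dual BGG complex (\cite[Sections 2 and 3]{TX}). That operator is defined on the Hilbert modular variety in characteristic zero, so no condition on $p$ is needed. We set
\[
 \Theta=\sum_\tau\Theta_\tau\colon\bigoplus_{\tau\in\Sigma}S^\dagger_{(\kk^{\{\tau\}},w)}\longrightarrow S^\dagger_{(\kk,w)}.
\]

\section{Galois representations}\label{sec:Gal}

The representation $\rho\colon\Gal_F\to\GL_2(L)$ is absolutely irreducible, totally odd, and unramified outside $\fN p$. Its restriction $\rho_\fp$ to $\Gal_{F_\fp}$ is semistable, with $\tau$-Hodge--Tate weights $\nu_\tau$ and $\nu_\tau+k_\tau-1$.

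For $\tau\in\Sigma_\fp$, let $D_\tau$ be the $\tau$-component of $D_\dR(\rho_\fp)$. It is a plane over $L$, and its Hodge filtration is given by a line $\Fil_\tau$. Let $W_\tau\subset D_\tau$ be the corresponding component of $D_\cris(\rho_\fp)$. By \emph{crystalline Frobenius} we mean the linear operator $\Phi=\varphi^{f_\fp}$ on $W_\tau$, where $f_\fp$ is the residue degree. Up to isomorphism, $(W_\tau,\Phi)$ depends only on $\fp$.

Local-global compatibility (\cite{Sai,Ski}) gives the following. If $\pi_\fp$ is unramified, then $W_\tau=D_\tau$ and the characteristic polynomial of $\Phi$ is the Hecke polynomial. Otherwise $W_\tau$ is a line on which $\Phi=\alpha_\fp$. In both cases $\alpha_\fp$ is an eigenvalue of $\Phi$ of algebraic multiplicity $\mu_\fp$.

\begin{defn}\label{defn:crit}
An embedding $\tau\in\Sigma_\fp$ is \emph{critical} if $\Fil_\tau\subset W_\tau^{\Phi=\alpha_\fp}$. Put $h_\fp=\dim W_\tau^{\Phi=\alpha_\fp}\in\{1,2\}$. The prime $\fp$ is \emph{scalar} if $h_\fp=2$.
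\end{defn}

\begin{lem}\label{lem:Qp}
Suppose that $\Sigma_\fp=\{\tau\}$. Then $\tau$ is critical if and only if $\rho_\fp$ is split and $\val_p(\alpha_\fp)=\nu_\tau+k_\tau-1$. If $\fp$ is irregular, then $\val_p(\alpha_\fp)=\frac{w-1}2$ and $\fp$ is not scalar.
\end{lem}

\begin{proof}
Let $\beta_\fp$ be the other eigenvalue of $\varphi$ on $D_{\mathrm{st}}(\rho_\fp)$, so that $\val_p(\alpha_\fp\beta_\fp)=w-1$. Suppose that $\tau$ is critical. Weak admissibility gives $\val_p(\alpha_\fp)\ge\nu_\tau+k_\tau-1$, hence $\val_p(\beta_\fp)\le\nu_\tau$. This excludes the Steinberg case, where $\beta_\fp=p\alpha_\fp$. Applied to the $\beta_\fp$-eigenline, weak admissibility shows that both inequalities are equalities. Both eigenlines are then weakly admissible, so $\rho_\fp$ splits.

Conversely, if $\rho_\fp$ is split and $\alpha_\fp$ has the stated valuation, then $\alpha_\fp$ belongs to the summand of larger Hodge--Tate weight, so $\tau$ is critical. Finally, if $\alpha_\fp=\beta_\fp$ then $\val_p(\alpha_\fp)=\frac{w-1}2$. So $\tau$ is not critical, and $\fp$ is not scalar.
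\end{proof}

\begin{lem}\label{lem:exc}
If $f$ is exceptional, then every $\fp\mid p$ has even ramification index.
\end{lem}

\begin{proof}
Let $\eta$ be the quadratic character of the CM extension. It is a summand of $\ad\rho$, so it is semistable, hence unramified, at $\fp$. It factors through $\chi(\Gal_F)\subset\ZZ_p^\times$, and is non-trivial on $-1$, the image of complex conjugation. The index of the image of inertia at $\fp$ in $\ZZ_p^\times$ divides the ramification index. If this were odd, the image would contain $-1$.
\end{proof}

\begin{thm}[{\cite[Theorem 5.4]{NT}; see also \cite{Tho}}]\label{thm:NT}
If $f$ is not exceptional, then $H^1_f(F,\ad\rho)=0$.
\end{thm}

The local components of $\pi$ are generic, so the local conditions $H^1_f$ and $H^1_g$ for $\ad\rho$ agree at all finite places (\cite[Section 1]{NT}). The conclusion of Theorem~\ref{thm:NT} therefore means that a first order deformation of $\rho$ is trivial if it is unramified outside $\fN p$ and de Rham above $p$.

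We also use the cohomology of $(\varphi,\Gamma)$-modules over the Robba ring of $F_\fp$. Over an affinoid algebra, it is computed by a perfect complex in degrees $[0,2]$ whose formation commutes with base change. It satisfies Tate duality and the Euler characteristic formula (\cite[Section 4.4]{KPX}). If $D$ is de Rham, then
\begin{equation}\label{eq:H0}
 H^0(D)=D_\cris(D)^{\varphi=1}\cap\Fil^0D_\dR(D).
\end{equation}
As $\varphi$ permutes the components of $D_\cris(D)$ cyclically, projection to any one component identifies $D_\cris(D)^{\varphi=1}$ with the invariants of $\varphi^{f_\fp}$ in that component.

\section{The eigenvariety}\label{sec:eigen}

The operator that varies analytically over $\cW$ is the normalized operator $u_\fp$, which equals $\prod_{\tau\in\Sigma_\fp}\tau(\varpi_\fp)^{-\nu_\tau}U_\fp$ in weight $(\kk,w)$. Slopes are taken for $\prod_\fp u_\fp$. We need two standard facts.

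\begin{enumerate}
 \item[(E1)] Given a weight and a bound $b$, there is an affinoid neighborhood $\Omega$ of the weight over which the families of overconvergent cusp forms of slope $\le b$ form a finite projective $\cO(\Omega)$-module. Its fibers are the spaces of overconvergent cusp forms of slope $\le b$. The space $\cE$ is glued from the spectra of the $\cO(\Omega)$-algebras generated by $T_\fl,S_\fl,u_\fp$ on these modules (\cite{AIPa,AIPb}).
 \item[(E2)] If an integral weight has all $k_\tau$ large in terms of $b$, then all overconvergent cusp forms of this weight and of slope $\le b$ are classical (\cite{Bij}; see also \cite{BP}).
\end{enumerate}

The weights in (E2) are Zariski dense in any small polydisc around an integral weight. So every point of $\cE$ of integral weight has a basis of affinoid neighborhoods in which classical points are Zariski dense. These neighborhoods are reduced. Indeed, in large weight and bounded slope the two roots of each Hecke polynomial above $p$ have different valuations, so $\cH$ acts semisimply. A nilpotent operator thus vanishes on a dense set of fibers, and is zero.

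Localize and complete the module in (E1) at $x$, and take the $\Lambda$-dual. This gives a faithful $T$-module $M$, finite free over $\Lambda$, with $M/\fm_\Lambda M$ dual to $V^\dagger$. The operators $U_\fl$ cut out a direct summand $M^+$ with $M^+/\fm_\Lambda M^+$ dual to $V^+$.

Let $y\in\cE$ have integral weight and absolutely irreducible Galois representation. On a small neighborhood $\cU$ of $y$, the pseudo-character carried by $\cE$ comes from a representation $\rho_\cU$. Let $\delta_\fp\colon F_\fp^\times\to\cO(\cU)^\times$ be the character with $\delta_\fp(\varpi_\fp)=u_\fp$ whose restriction to the units interpolates $z\mapsto\prod_{\tau\in\Sigma_\fp}\tau(z)^{-\nu_\tau}$. Put
\[
 \bD_{\cU,\fp}=D_\rig(\rho_\cU|_{\Gal_{F_\fp}})(\delta_\fp^{-1}).
\]
At a point of integral weight, this twist divides $\Phi$ by the $U_\fp$-eigenvalue and subtracts $\nu_\tau$ from the $\tau$-Hodge--Tate weights. By \eqref{eq:H0}, the fiber of $\bD_{\cU,\fp}$ at a classical point has non-zero $H^0$. By semicontinuity,
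\begin{equation}\label{eq:period}
 H^0(\bD_{\cU,\fp}\otimes k(z))\neq0\qquad\text{for all }z\in\cU.
\end{equation}
This is the continuation of crystalline periods of \cite{Kis,KPX,Liu}.

\section{Classicality theorems}\label{sec:class}

For $J\subset\Sigma$, let $V_J^+\subset V_J^\dagger\subset S^\dagger_{(\kk^J,w)}$ be the generalized eigenspaces of $\cH^+$ and $\cH$ for the eigenvalues of $f$.

\begin{lem}\label{lem:comp}
If $V_J^\dagger\ne0$, then every $\tau\in J$ is critical.
\end{lem}

\begin{proof}
There is a point of $\cE$ of weight $(\kk^J,w)$ with Galois representation $\rho$ and $U_\fp$-eigenvalues $\alpha_\fp$. For $\tau\in J\cap\Sigma_\fp$, the value of $\nu_\tau$ at this point is the larger $\tau$-Hodge--Tate weight of $\rho$. By \eqref{eq:period} and \eqref{eq:H0}, the space $W_\tau^{\Phi=\alpha_\fp}$ meets $\Fil_\tau$ non-trivially.
\end{proof}

The next identity combines the locally analytic BGG resolution, as used by Urban \cite{Urb}, with Chenevier's method of comparing traces \cite{Che}.

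\begin{prop}\label{prop:BGG}
For $*\in\{\dagger,+\}$ we have $\sum_{J\subset\Sigma}(-1)^{\#J}\dim V_J^*=\dim V^\cl$.
\end{prop}

\begin{proof}
Let $Y$ be the complex Hilbert modular variety of tame level $K_1(\fN)$ and Iwahori level at $p$. For $\lambda\in\cW$, let $\cA_\lambda$ be the coefficient system on $Y$ given by locally analytic induction. For cohomological $\lambda$, let $\cV_\lambda\subset\cA_\lambda$ be the algebraic one. We use three facts from \cite[Sections 3 and 4]{Urb} and \cite[Section 3]{Han}.
\begin{enumerate}
 \item[(i)] Locally on $\cW$, the slope $\le b$ parts of the complexes $R\Gamma(Y,\cA_\lambda)$ are the fibers of a perfect complex with a Hecke action.
 \item[(ii)] If all $k_\tau$ are large in terms of $b$, then $H^\bullet(Y,\cA_\lambda)$ and $H^\bullet(Y,\cV_\lambda)$ have the same slope $\le b$ part.
 \item[(iii)] Write $m(\cdot)$ for the alternating sum of the dimensions of the generalized eigenspaces of $f$ in $H^\bullet(Y,\cdot)$. The BGG resolution gives $m(\cV_{(\kk,w)})=\sum_J(-1)^{\#J}m(\cA_{(\kk^J,w)})$.
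\end{enumerate}
By the Eichler--Shimura isomorphism (\cite{Har}), the cuspidal part of $H^\bullet(Y,\cV_\lambda)$ consists of $2^d$ copies of $S_\lambda$ in degree $d$. The remaining eigensystems have reducible Galois representations, and there are none unless all $k_\tau$ are equal. In particular $m(\cV_{(\kk,w)})=(-2)^d\dim V^\cl$. It remains to prove that $m(\cA_{(\kk^J,w)})=(-2)^d\dim V_J^*$.

Take $b$ large, a small polydisc $\Omega$ around $(\kk^J,w)$, and a normalized Hecke operator $t$. Consider the alternating trace of $t$ on the complex in (i), and $(-2)^d$ times its trace on the module in (E1). Both are analytic functions on $\Omega$. If $d>1$, then by (ii) and (E2) they agree at all integral weights whose $k_\tau$ are large and not all equal. These weights are Zariski dense, so the functions agree. If $d=1$, the same argument shows that they differ by the traces of $t$ on finitely many ordinary Eisenstein families, and these do not contain the eigensystem of $f$. Now specialize to $(\kk^J,w)$ and use linear independence of characters.
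\end{proof}

\begin{cor}\label{cor:class}
If $V^\dagger\ne V^\cl$, or if $f$ is in the image of $\Theta$, then $c>0$. If $V^+\ne V^\cl$, then $f$ is in the image of $\Theta$.
\end{cor}

\begin{proof}
If $V^\dagger\neq V^\cl$, then $V_J^\dagger\ne0$ for some $J\ne\emptyset$ by Proposition~\ref{prop:BGG}. If $f$ is in the image of $\Theta$, then projecting a preimage to generalized eigenspaces shows that some $V^\dagger_{\{\tau\}}$ is non-zero. In both cases Lemma~\ref{lem:comp} gives $c>0$.

If $V^+\ne V^\cl$, then some $V_J^+$ with $J\ne\emptyset$ contains an $\cH^+$-eigenform. Its image under $\prod_{\tau\in J}\Theta_\tau$ is non-zero and has the same $\cH^+$-eigenvalues as $f$. It is therefore a non-zero multiple of $f$.
\end{proof}

\section{Galois deformations}\label{sec:def}

In this section $f$ may be exceptional.

\subsection{Galois deformation rings}
Consider the deformations of $\rho$ to Artinian local $L$-algebras that are unramified outside $\fN p$ and have determinant $\det\rho\cdot\exp(-\omega\log\chi)$ for some $\omega$ in the maximal ideal. They are pro-represented by a complete Noetherian local $L$-algebra $P=P^0[\![\omega]\!]$, where $P^0$ is the deformation ring with fixed determinant.

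The two $\tau$-Hodge--Tate weights of $\rho$ are distinct. So the $\tau$-Sen polynomial of the universal deformation $\rho_P$ splits over $P$. We write its weights as
\[
 \nu_\tau+\tfrac12(\omega-\kappa_\tau)\qquad\text{and}\qquad\nu_\tau+k_\tau-1+\tfrac12(\omega+\kappa_\tau),\qquad\kappa_\tau\in\fm_P.
\]
Set
\[
 S=P[\![a_\fp:\fp\mid p]\!],\qquad \fm=\fm_S,\qquad\fb=\fm_PS.
\]
Note that $\fb\cap\fm^2=\fm\fb$. Deform the character $\delta_{\fp,x}$ to $\delta_{\fp,S}\colon F_\fp^\times\to S^\times$ by setting, for units $z$,
\[
 \delta_{\fp,S}(z)=\delta_{\fp,x}(z)\exp\Big(-\tfrac12\sum_{\tau\in\Sigma_\fp}(\omega-\kappa_\tau)\,\tau(\log z)\Big),\qquad
 \delta_{\fp,S}(\varpi_\fp)=u_\fp(x)(1+a_\fp).
\]

Let $\cU$ be a small neighborhood of $x$. At each classical point $y\in\cU$, the character $\det\rho_y\cdot\chi^{w(y)-1}$ factors through one fixed finite ray class group. Hence $\rho_\cU$ satisfies the determinant condition over $T$, and we obtain a map $P\to T$. The Sen polynomial varies analytically, and classical points are dense. So $\omega$ and $\kappa_\tau$ map to the local coordinates $w-w(x)$ and $k_\tau-k_\tau(x)$ on $\cW$, and $\Lambda=L[\![\omega,\kappa_\tau:\tau\in\Sigma]\!]$.

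Sending $a_\fp$ to $u_\fp/u_\fp(x)-1$ extends this to a map $S\to T$, which takes $\delta_{\fp,S}$ to $\delta_\fp$. It is surjective, because its image contains $\Lambda$ and the Hecke operators. The trace of the deformation acting on $V^\cl$ is constant, so $\fb$ kills $V^\cl$.

For the rest of this section fix $\fp$, and write $h=h_\fp$ and $n=n_\fp$. For an Artinian local $S$-algebra $A$, put
\[
 \bD_A=D_\rig(\rho_P|_{\Gal_{F_\fp}}\otimes_PA)(\delta_{\fp,S}^{-1}),\qquad D=\bD_L.
\]
The $\tau$-Sen weights of $\bD_A$ are $0$ and $k_\tau-1+\kappa_\tau$. We identify the $\tau$-component of $D_\dR(D)$ with $D_\tau$. By \eqref{eq:H0}, the projection $e\mapsto e_\tau$ is an isomorphism
\[
 H^0(D)\xrightarrow{\ \sim\ }W_\tau^{\Phi=\alpha_\fp}\subset D_\tau\qquad(\tau\in\Sigma_\fp).
\]
The Tate dual of $D$ has only negative weights, so $H^2(D)=0$. Thus $\dim H^0(D)=h$ and $\dim H^1(D)=h+2n$.

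Choose minimal free representatives of $R\Gamma(\bD_{S/\fm^i})$, compatibly in $i$, and pass to the limit. We get a map
\[
 \partial\colon S^h\longrightarrow S^{h+2n},\qquad\partial\equiv0\bmod\fm,
\]
such that $\partial\otimes_SA$ computes the cohomology of $\bD_A$.

\begin{lem}\label{lem:minors}
The $h\times h$ minors of $\partial$ vanish in $T$.
\end{lem}

\begin{proof}
After shrinking $\cU$, the complex $R\Gamma(\bD_{\cU,\fp})$ is represented by a map $\cO(\cU)^h\to\cO(\cU)^{h+2n}$. By \eqref{eq:period} its maximal minors vanish at every point. They are zero since $\cU$ is reduced. Over each Artinian quotient of $T$, this complex is isomorphic to the one defined by $\partial$.
\end{proof}

\subsection{First order computations}
We recall the dual exponential map; see \cite[Section 2]{Nak}. For a $(\varphi,\Gamma)$-module $D'$ there are maps $H^i(D')\to H^i(\Gamma,D_\dif(D'))$ compatible with connecting homomorphisms, and $H^0(\Gamma,D_\dif(D'))=D_\dR(D')$. If $D'$ is de Rham, cup product with $\log\chi$ identifies $D_\dR(D')$ with $H^1(\Gamma,D_\dif(D'))$, and $\Fil^iD_\dR(D')$ with $H^1(\Gamma,t^iD^+_\dif(D'))$. In particular we have maps $\exp^*_\tau\colon H^1(D)\to D_\tau$.

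A tangent vector $\xi$ of $S$ defines a self-extension $\bD_\xi$ of $D$. Its connecting map $H^0(D)\to H^1(D)$ is the derivative $\xi(\partial)$. Its connecting map for $D_\dif$ is given by endomorphisms $\nabla_\tau(\xi)$ of $D_\tau$, which depend linearly on $\xi$. They are the first order part of Fontaine's nilpotent operator, on which the local models of \cite{BHS} are based. By construction, $\bD_\xi$ is de Rham if and only if $\nabla_\tau(\xi)=0$ for all $\tau\in\Sigma_\fp$. Moreover
\begin{equation}\label{eq:nabla}
 \exp^*_\tau(\xi(\partial)e)=\nabla_\tau(\xi)e_\tau\qquad\text{for }e\in H^0(D).
\end{equation}

\begin{lem}\label{lem:nabla}
The map $\nabla_\tau(\xi)$ sends $D_\tau$ into $\Fil_\tau$. It acts on $\Fil_\tau$ by $\pm\xi(\kappa_\tau)$, with a sign independent of $\xi$.
\end{lem}

\begin{proof}
The connecting maps for the lattices $t^iD_\dif^+$ show that $\nabla_\tau(\xi)$ preserves the Hodge filtration. On the $i$-th graded piece it is the connecting map for the twisted Sen module $t^iD^+_\dif/t^{i+1}D^+_\dif$. Lift an invariant vector of this module to an eigenvector of the Sen operator, with eigenvalue $\varepsilon\beta$. An element $\gamma\in\Gamma$ near $1$ multiplies the lift by $1+\varepsilon\beta\log\chi(\gamma)$. So the connecting map is $\beta$, which up to sign is the derivative of the Sen weight lifting $i$. The two Sen weights are $0$ and $k_\tau-1+\kappa_\tau$.
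\end{proof}

Choose linear forms $\ell_\tau\colon D_\tau\to L$ that are non-zero on $\Fil_\tau$.

\begin{prop}\label{prop:X}
For a suitable basis of $S^h$, there is an $(h+n)\times h$ matrix $X_\fp$ whose rows are linear combinations of the rows of $\partial$, and which has the following form. It consists of an $h\times h$ block $A_\fp$ and of rows $B_\tau$ for $\tau\in\Sigma_\fp$, such that:
\begin{enumerate}
 \item $A_\fp\equiv a_\fp^{\mu_\fp}\bmod\fb$ if $h=1$, and $A_\fp\equiv a_\fp\cdot\mathrm{Id}\bmod\fb$ if $h=2$;
 \item the entries of $B_\tau$ lie in $\fb$;
 \item $\xi(B_\tau)e=\ell_\tau(\nabla_\tau(\xi)e_\tau)$ for all tangent vectors $\xi$ of $S$ and all $e\in H^0(D)=L^h$.
\end{enumerate}
\end{prop}

\begin{proof}
Modulo $\fb$, the family $\bD$ is the twist of $D$ by the unramified character sending $\varpi_\fp$ to $(1+a_\fp)^{-1}$. It is defined over the discrete valuation ring $L[\![a_\fp]\!]$. So we may choose bases in which $\partial\bmod\fb$ is in Smith normal form, with diagonal entries $a_\fp^{m_1},\dots,a_\fp^{m_h}$, where $1\le m_i\le\infty$.

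Let $D^{(m)}$ be this family over $L[a_\fp]/a_\fp^m$. It is de Rham. By \eqref{eq:H0}, $H^0(D^{(m)})$ is the kernel of $\Phi-\alpha_\fp(1+a_\fp)$ on $W_\tau\otimes L[a_\fp]/a_\fp^m$. The cokernel of this endomorphism is $W_\tau/(\Phi-\alpha_\fp)^mW_\tau$. Hence $\sum_i\min(m_i,m)=\mu_\fp$ for all $m\ge2$, and so $\sum_im_i=\mu_\fp$. Taking $A_\fp$ to be the first $h$ rows of $\partial$ gives (1).

For $i\le h$, the $i$-th basis vector of $H^1(D)$ is in the image of the connecting map of
\[
 0\to D\to D^{(m_i+1)}\to D^{(m_i)}\to0.
\]
All three terms are de Rham, so the connecting map for $D_\dif$ is zero. Thus $\exp_\tau^*$ kills the first $h$ basis vectors. Using our basis, extend $\ell_\tau\circ\exp^*_\tau$ to a linear form on $S^{h+2n}$, and let $B_\tau$ be its composite with $\partial$. This is a combination of the last $2n$ rows of $\partial$, which proves (2). Part (3) follows from \eqref{eq:nabla}.
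\end{proof}

\begin{defn}\label{defn:R}
Let $R$ be the quotient of $S$ by the maximal minors of all the matrices $X_\fp$.
\end{defn}

By Lemma~\ref{lem:minors}, the surjection $S\to T$ factors through $R$.

\begin{lem}\label{lem:rel}
Let $\tau\in\Sigma_\fp$ be critical. Then $\kappa_\tau-B_\tau e\in\fm\fb$ for some $e\in L^h$. Moreover, putting $a=a_\fp^{h-1}$, we have
\[
 a\kappa_\tau\in (a\fm\fb+\fb^2)R .
\]
\end{lem}

\begin{proof}
Choose $e\in H^0(D)$ such that $e_\tau$ spans $\Fil_\tau$. By Lemma~\ref{lem:nabla} and Proposition~\ref{prop:X}(3), we can scale $e$ so that $\xi(B_\tau e)=\xi(\kappa_\tau)$ for all $\xi$. Then $\kappa_\tau-B_\tau e\in\fm^2\cap\fb=\fm\fb$.

It remains to see that $aB_\tau$ has entries in $\fb^2R$. If $h=1$, then $B_\tau=0$ in $R$. If $h=2$, consider the two minors formed from $B_\tau$ and a row of $A_\fp$. Up to sign and modulo $\fb^2$, they are the two entries of $a_\fp B_\tau$.
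\end{proof}

\subsection{The ramification criterion}

\begin{prop}\label{prop:noncl}
If $c>0$, then $V^+\ne V^\cl$.
\end{prop}

\begin{proof}
Let $\tau\in\Sigma_\fp$ be critical, and let $a$ be as in Lemma~\ref{lem:rel}. Suppose that $V^+=V^\cl$. Then $\fb$ kills $N=M^+/\fm_\Lambda M^+$. So $\fb M^+\subset\fm_\Lambda M^+$ and $\fb^2M^+\subset\fm_\Lambda^2M^+$. Lemma~\ref{lem:rel} now gives
\[
 a\kappa_\tau M^+\subset a\fm\,\fm_\Lambda M^++\fm_\Lambda^2M^+.
\]
Since $M^+$ is free over $\Lambda$, we have $\fm_\Lambda M^+/\fm^2_\Lambda M^+=N\otimes_L\fm_\Lambda/\fm_\Lambda^2$. Comparing coefficients of $\kappa_\tau$ yields $aN\subset\fm aN$, so $aN=0$ by Nakayama's lemma. But the ring $C$ of \eqref{eq:C} acts faithfully on $N$, and $a\ne0$ in $C$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Corollary~\ref{cor:class}, each of (a) and (b) implies (c). Conversely, (c) gives $V^+\ne V^\cl$ by Proposition~\ref{prop:noncl}. This implies (a), and it implies (b) by Corollary~\ref{cor:class}.

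If $\dim V^\dagger=1$, then $M$ has rank one over $\Lambda$, so $T=\Lambda$. Thus (1) implies (2). If $c=r=0$, then $V^\dagger=V^\cl$ is a line. Thus (2) implies (3).

Finally assume (3). If $r>0$, then $T/\fm_\Lambda T$ surjects onto $C\ne L$, so $x$ is ramified. If $r=0$, there is a critical $\tau$, and $h_\fp=1$ for all $\fp$. Lemma~\ref{lem:rel} gives $\kappa_\tau\in\fm_T^2$. So the injection $\Lambda\to T$ is not surjective, and again $T/\fm_\Lambda T\ne L$.
\end{proof}

\section{Local rings of the eigenvariety}\label{sec:local}

\subsection{An \texorpdfstring{$R=T$}{R=T} criterion}
The following statement is purely algebraic, although its notation is chosen to match the application.

\begin{prop}\label{prop:crit}
Let $(S,\fm)$ be a power series ring over $L$, and let $\fb\subset\fm$ be an ideal such that $S_0=S/\fb$ is regular of dimension $s$. For each $\fp$ in a set with $s$ elements, let $X_\fp$ be an $(h_\fp+n_\fp)\times h_\fp$ matrix with entries in $\fm$. Suppose that it consists of a square block $A_\fp$ and of $n_\fp\geq1$ further rows $B_\tau$, $\tau\in\Sigma_\fp$. Let $R$ be the quotient of $S$ by the maximal minors of all the $X_\fp$, and put $g=\sum_\fp(n_\fp+1)$. Let $M$ be a finitely generated $R$-module. Assume that:
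\begin{enumerate}
 \item the entries of all the $B_\tau$ lie in $\fb$, and together are linearly independent in $\fm/\fm^2$;
 \item $C=S_0/(\det A_\fp)_\fp$ is Artinian and acts faithfully on $M/\fb M$;
 \item $M$ is Cohen--Macaulay of dimension $\dim S-g$.
\end{enumerate}
Then $R$ acts faithfully on $M$. Moreover $R$ is Cohen--Macaulay of dimension $\dim S-g$ and of type $\prod_\fp\dim\Sym^{n_\fp}(L^{h_\fp})$.
\end{prop}

\begin{proof}
A bar denotes reduction modulo $\fm$. Let $\mathsf F_\fp$ be the $L$-vector space with basis indexed by the rows of $X_\fp$, and let $\mathsf G_\fp=L^{h_\fp}$. We view $X_\fp$ as a map $S\otimes\mathsf F_\fp\to S\otimes\mathsf G_\fp$. Its Eagon--Northcott complex $E^\fp$ (\cite[Appendix A2.6]{Eis}) has terms
\[
 E^\fp_0=S,\qquad E^\fp_i=S\otimes{\textstyle\bigwedge^{h_\fp+i-1}}\mathsf F_\fp\otimes(\Sym^{i-1}\mathsf G_\fp)^*\qquad(1\le i\le n_\fp+1).
\]
The first differential sends a wedge of $h_\fp$ rows to the corresponding minor. The others delete one row at a time:
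\begin{equation}\label{eq:EN}
 e_1\wedge\dots\wedge e_m\otimes\phi\longmapsto\sum_j(-1)^{j-1}\,e_1\wedge\dots\wedge\widehat{e_j}\wedge\dots\wedge e_m\otimes\phi\big(X_\fp(e_j)\cdot-\big).
\end{equation}
The complex $E^\fp$ is split exact at every prime of $S$ that does not contain all maximal minors of $X_\fp$. The transpose of its last differential has cokernel $\Sym^{n_\fp}(\coker X_\fp)$.

Let $E=\bigotimes_\fp E^\fp$. This is a complex of free modules in degrees $0,\dots,g$, with $H_0(E)=R$, whose differential $d_E$ vanishes modulo $\fm$. We do not yet know that it is a resolution. Let $Q$ be the minimal free resolution of $M$ over $S$. By (3) it has length $g$.

By (2), the elements $\det A_\fp$ form a regular sequence in $S_0$, so the socle of $C$ is a line. Choose $v\in M$ whose image in $M/\fb M$ is not killed by this line. Then the map $C\to M/\fb M$, $1\mapsto v$, is injective. Lift the map $R\to M$, $1\mapsto v$, to a chain map $\psi\colon E\to Q$. Let $\theta_\fp\in\bar E_1^\fp$ be the wedge of the rows of $A_\fp$, and let $\theta=\bigotimes_\fp\theta_\fp$. It is one of the standard basis vectors of $\bar E_s$.

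\smallskip
\emph{Step 1: if $z\in\bar E_s$ has non-zero $\theta$-coefficient, then $\bar\psi(z)\ne0$.}
Let $K=\bigotimes_\fp[S_0\xrightarrow{\det A_\fp}S_0]$, the minimal free resolution of $C$ over $S_0$. Map $E^\fp\otimes S_0$ to the $\fp$-th factor by the identity in degree $0$, and by taking the $\theta_\fp$-coefficient in degree $1$. This is a chain map because the $B_\tau$ vanish in $S_0$. The tensor product of these maps is a chain map $E\otimes S_0\to K$, which in degree $s$ takes the $\theta$-coefficient.

Let $Q^0$ be the minimal free resolution of $M/\fb M$ over $S_0$. We have two chain maps
\[
 E\otimes S_0\xrightarrow{\psi}Q\otimes S_0\to Q^0,\qquad E\otimes S_0\to K\to Q^0,
\]
both lifting $1\mapsto v$. They are homotopic. All differentials vanish modulo $\fm$, so the two maps agree modulo $\fm$. Now $\bar K_s\to\bar Q_s^0$ is the map $\Tor_s^{S_0}(C,L)\to\Tor_s^{S_0}(M/\fb M,L)$. Since $S_0$ is regular of dimension $s$, this is the induced map on socles, which is injective. Step 1 follows.

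\smallskip
\emph{Step 2: $\bar\psi$ is injective in degree $g$.}
Let $\xi$ be a tangent vector of $S$. Differentiating $\psi d_E=d_Q\psi$, and using $\bar d_E=\bar d_Q=0$, gives $\bar\psi\circ\xi(d_E)=\xi(d_Q)\circ\bar\psi$. So $\ker\bar\psi$ is stable under all the operators $\xi(d_E)$.

A non-zero $z\in\bar E_g$ is the wedge of all rows tensored with a non-zero linear form $\phi$ on $\bigotimes_\fp\Sym^{n_\fp}\mathsf G_\fp$. Choose vectors $y_\tau\in\mathsf G_\fp$, for all $\fp$ and $\tau\in\Sigma_\fp$, such that
\[
 \phi\Big(\bigotimes_\fp\prod_{\tau\in\Sigma_\fp}y_\tau\Big)\ne0.
\]
By (1) there are tangent vectors $\xi_\tau$ with $\xi_\tau(B_\tau)=y_\tau$ and $\xi_\tau(B_\sigma)=0$ for all $\sigma\ne\tau$. Apply the $g-s$ operators $\xi_\tau(d_E)$ to $z$ in some order, and call the result $z'\in\bar E_s$.

By \eqref{eq:EN}, a contribution to the $\theta$-coefficient of $z'$ arises only if the deleted rows are exactly the rows $B_\sigma$. Among these, the operator $\xi_\tau(d_E)$ can only delete $B_\tau$. Hence the $\theta$-coefficient of $z'$ is $\pm\phi(\bigotimes_\fp\prod_\tau y_\tau)\neq0$. Step 1 gives $\bar\psi(z')\ne0$, so $\bar\psi(z)\ne0$.

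\smallskip
\emph{Step 3: conclusion.}
By Step 2, the transpose $Q_g^*\to E_g^*$ is surjective. It induces a surjection
\[
 \Ext^g_S(M,S)\twoheadrightarrow N:=\coker(E_{g-1}^*\to E_g^*)=\bigotimes_\fp\Sym^{n_\fp}(\coker X_\fp).
\]
The support of $N$ is $\Spec R$. So $M$ has support $\Spec R$, and $\dim R=\dim S-g$. Thus $E$ has length $g$ and is exact at all primes of height less than $g$. By the acyclicity lemma, it is a minimal free resolution of $R$.

It follows that $R$ is Cohen--Macaulay, that its type is the rank of $E_g$, and that $N$ is its canonical module. In particular $N$ is a faithful $R$-module. An element of $R$ that kills $M$ also kills $\Ext^g_S(M,S)$, hence $N$, and is therefore zero.
\end{proof}

\subsection{Computing tangent spaces}
We return to the notation of Section~\ref{sec:def}, and assume that $f$ is not exceptional.

\begin{lem}\label{lem:smooth}
The ring $S$ is a power series ring over $L$ in $2d+1+s$ variables. The map
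\[
 \xi\longmapsto\big(\xi(\omega),\ (\nabla_\tau(\xi))_\tau,\ (\xi(a_\fp))_\fp\big)
\]
is an isomorphism from its tangent space onto $L\oplus\bigoplus_{\tau\in\Sigma}\Hom(D_\tau,\Fil_\tau)\oplus L^s$.
\end{lem}

\begin{proof}
Let $\xi$ be in the kernel. Lemma~\ref{lem:nabla} gives $\xi(\kappa_\tau)=0$ for all $\tau$, so the characters $\delta_{\fp,S}$ are constant along $\xi$. At every $\fp$ the module $\bD_\xi$ is de Rham, and hence so is the deformation of $\rho$ defined by $\xi$. This deformation is trivial by Theorem~\ref{thm:NT}. Thus $\xi=0$, and the tangent space of $S$ has dimension at most $2d+1+s$.

On the other hand, $\rho$ is irreducible and totally odd. Obstruction theory and the global Euler characteristic formula give
\[
 \dim P^0\ge\dim H^1(\Gal_{F,\fN p},\ad^0\rho)-\dim H^2(\Gal_{F,\fN p},\ad^0\rho)=2d,
\]
where $\Gal_{F,\fN p}$ is the Galois group of the maximal extension unramified outside $\fN p\infty$. So $\dim S\ge2d+1+s$, and both claims follow.
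\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
(1) We apply Proposition~\ref{prop:crit} to the matrices of Proposition~\ref{prop:X} and to the module $M$ of Section~\ref{sec:eigen}. Here $g=d+s$.

The maps $e\mapsto e_\tau$ are injective. So Lemma~\ref{lem:smooth} and Proposition~\ref{prop:X}(3) show that the rows $\xi(B_\tau)$ can be prescribed arbitrarily. Together with Proposition~\ref{prop:X}(2), this gives the first hypothesis. By Proposition~\ref{prop:X}(1), the ring $S_0/(\det A_\fp)_\fp$ is the ring $C$ of \eqref{eq:C}. It acts faithfully on $M/\fb M$, since this module surjects onto the dual of $V^\cl$. Finally $M$ is finite free over $\Lambda$, so it is Cohen--Macaulay of dimension $d+1=\dim S-g$.

Hence $R$ acts faithfully on $M$, and the surjection $R\to T$ is an isomorphism. The ring $T$ is Cohen--Macaulay, and finite over the regular ring $\Lambda$ of the same dimension. So it is free over $\Lambda$.

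(2) The minors at scalar primes lie in $\fm^2$. By (1), the space $T_x\cE$ is therefore cut out in the tangent space of $S$ by the equations
\begin{equation}\label{eq:tan}
 \xi(A_\fp)=0,\qquad\xi(B_\tau)=0\qquad(\fp\text{ not scalar},\ \tau\in\Sigma_\fp).
\end{equation}
For the fiber we add the equations $\xi(\omega)=0$ and $\xi(\kappa_\tau)=0$ for all $\tau\in\Sigma$.

First impose all of these except the equations $\xi(A_\fp)=0$. They say that $\xi(\omega)=0$, that each $\nabla_\tau(\xi)$ kills $\Fil_\tau$, and that for non-scalar $\fp$ it also kills the line $W_\tau^{\Phi=\alpha_\fp}$. This leaves a line of choices for $\nabla_\tau(\xi)$ if $\tau$ is critical, and forces $\nabla_\tau(\xi)=0$ otherwise. By Lemma~\ref{lem:smooth}, the resulting space has dimension $c+s$.

This space contains the $s$-dimensional subspace of vectors that vanish on $\fb$. On that subspace, $\xi(A_\fp)=\xi(a_\fp)$ whenever $\mu_\fp=1$. So the $s-r$ primes with $\mu_\fp=1$ impose independent equations, and the dimension drops to $c+r$. Only $r'$ equations remain, which proves (2).

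(3) Let $Y_\fp$ be a matrix of new variables of the same size as $X_\fp$, and let $m$ be the total number of new variables. Let $Z$ be the quotient of $S[\![(Y_\fp)_\fp]\!]$ by the maximal minors of all the $Y_\fp$. Its dimension is $d+1+m$. If $h_\fp=1$, then $Y_\fp=0$ in $Z$. If $h_\fp=2$, the minors of $Y_\fp$ define the cone over the Segre variety $\mathbb P^1\times\mathbb P^{n_\fp+1}$, which has degree $n_\fp+2$. So $Z$ has multiplicity $\prod_{\fp\text{ scalar}}(n_\fp+2)$.

By (1), $T/\fm_\Lambda T$ is the quotient of $Z$ by the $m$ entries of the matrices $Y_\fp-X_\fp$, together with $\omega$ and the $\kappa_\tau$. These elements thus form a system of parameters of $Z$. If $\tau$ is critical and induces a non-scalar prime, then $-B_\tau$ is one of the parameters. By Lemma~\ref{lem:rel}, we may then replace $\kappa_\tau$ by an element of $\fm_Z^2$ without changing the ideal.

The colength of a system of parameters $z_i\in\fm_Z^{b_i}$ is at least $\prod_ib_i$ times the multiplicity of $Z$ (\cite[Theorem 14.9]{Mat}). This gives the bound.

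(4) The type is given by Proposition~\ref{prop:crit}, since $\dim\Sym^{n}(L^h)$ equals $1$ for $h=1$ and $n+1$ for $h=2$. If $r'=0$, the equations \eqref{eq:tan} are linearly independent, by the same reasoning as in (1) and (2). Hence
\[
 \dim T_x\cE=2d+1+s-\sum_{\fp\text{ not scalar}}(n_\fp+1)=d+1+\sum_{\fp\text{ scalar}}(n_\fp+1).\qedhere
\]
\end{proof}

\begin{rmk}
The proof of Theorem~\ref{thm:B} uses only that $C$ acts faithfully on $V^\cl$, and not that $V^\cl$ has rank one over $C$. So that theorem also holds when $f$ is old at primes dividing $\fN$.
\end{rmk}

\end{document}
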